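\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\def\qed{\hfill \rule{4pt}{7pt}}
\newcommand{\de}{\setminus}
\newcommand{\val}{{\rm val}}
\newcommand{\ex}{{\rm ex}}
\title{\bf Ranking Beyond Tournaments:\\ Duality, Efficiency, and Recognition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A digraph is {\em cycle ideal} (CI) if the linear relaxation of its feedback arc set problem is exact for all nonnegative integral arc weights. It is {\em cycle Mengerian} (CM) if, for all such weights, the weight of a minimum feedback arc set equals the size of a maximum cycle packing. These two classes are well understood within tournaments, but characterizing them in general is a long-standing problem. We prove three theorems about arbitrary digraphs. First, a digraph is CI if and only if it is CM. Second, a minimum feedback arc set and a maximum cycle packing in any arc-weighted CM digraph can be found by a combinatorial strongly polynomial algorithm, which needs no structural information. Third, recognizing CM digraphs is co-$NP$-complete, even when one vertex lies on all cycles but one. So, unless $NP=$ co-$NP$, no structure theorem can give short certificates of membership in this class.

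\vskip 4mm
\noindent {\bf OR/MS subject classification.} Primary: Programming/graphs.
\end{abstract}

\newpage

\section{Introduction}

Suppose that players are to be ranked from the results of their games, so that as few results as possible contradict the ranking. If every two players have met once, this is the feedback arc set problem on a tournament. In this paper the schedule of games is arbitrary and the results carry weights.

Let $G=(V,A)$ be a digraph and let $w\in\mathbb Z_+^A$. All cycles are directed, and are identified with their arc sets. A {\em feedback arc set} (FAS) is a set of arcs meeting every cycle. A {\em cycle packing} is a list of cycles, not necessarily distinct, in which each arc $e$ is used at most $w(e)$ times. We write $\tau_w$ for the minimum weight of an FAS and $\nu_w$ for the maximum size of a cycle packing. With $M$ the cycle-arc incidence matrix of $G$, the fractional versions of these parameters are
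\[
\tau_w^*:=\min\{w^Tx:\ x\ge 0,\ Mx\ge {\bf 1}\}\quad\mbox{and}\quad
\nu_w^*:=\max\{y^T{\bf 1}:\ y\ge 0,\ y^TM\le w^T\},
\]
and $\nu_w\le\nu_w^*=\tau_w^*\le\tau_w$. The digraph $G$ is {\em cycle ideal} (CI) if $\tau_w^*=\tau_w$ for all $w\in\mathbb Z_+^A$, and {\em cycle Mengerian} (CM) if $\nu_w=\tau_w$ for all $w\in\mathbb Z_+^A$. The CI digraphs are the {\em weakly acyclic} digraphs of Gr\"otschel, J\"unger, and Reinelt \cite{GJR}. The CM digraphs are those for which the system $Mx\ge{\bf 1}$, $x\ge0$ is totally dual integral \cite{EG}. Plainly CM implies CI. For general $0$-$1$ matrices $M$ the converse is false; see \cite{CGM}.

These properties have so far been studied one class at a time. Planar digraphs are CM by the theorem of Lucchesi and Younger \cite{LY}. So are tournaments on five vertices \cite{ACM,BFM} and, more generally, digraphs with no $K_{3,3}$ minor; see Barahona, Fonlupt, and Mahjoub \cite{BFM} and Nutov and Penn \cite{NP}. Seymour \cite{Se} proved the min-max relation for Eulerian digraphs that are linklessly embeddable. Guenin and Thomas \cite{GT} and Guenin \cite{G} found excluded-minor characterizations for versions in which the vertices have capacities. Those versions are more restrictive: they fail for the bidirected triangle, which is planar and hence CM. Chen et al.\ \cite{CDZZ1,CDZZ2} showed that a tournament is CI if and only if it is CM, and that this happens exactly when it contains none of four M\"obius ladders. Song, Yang, and Zang \cite{SYZ} used the structure of these tournaments to find a maximum cycle packing in $O(|V|^7)$ time and a minimum FAS in $O(|V|^9)$ time. They point out that the characterization of CI and CM digraphs in general has resisted much effort.

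The purpose of this paper is to treat all digraphs. Call $w\in\mathbb Z_+^A$ {\em critical} if lowering any positive entry by one lowers $\tau_w$. Call $w$ a {\em circulation} if, at every vertex, the entering arcs and the leaving arcs have the same total weight.

\begin{theorem}\label{thm:dual}
For every digraph $G$, the following are equivalent:
\begin{itemize}
\item[(i)] $G$ is cycle ideal;
\item[(ii)] every critical weight function on $G$ is a circulation; and
\item[(iii)] $G$ is cycle Mengerian.
\end{itemize}
\end{theorem}

Conforti and Cornu\'ejols \cite{CC} conjectured that every clutter with the packing property is Mengerian. Such clutters are ideal by a theorem of Lehman (see \cite{CGM}), so Theorem \ref{thm:dual} confirms the conjecture for the clutter of cycles of any digraph. The proof of the theorem is short. It combines a complementary slackness argument familiar from the study of minimally nonpacking clutters \cite{CGM} with the fact that a difference of circulations is a circulation.

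A minimum FAS in a CI digraph can be found by linear programming \cite{GJR}, but this does not give an integral cycle packing. Our second theorem solves both problems without a linear programming solver.

\begin{theorem}\label{thm:alg}
Let $G=(V,A)$ be a CM digraph and let $w\in\mathbb Z_+^A$. Then a minimum FAS and a maximum cycle packing in $(G,w)$ can be found in strongly polynomial time, by an algorithm whose only subroutines are shortest cycle computations and Gaussian elimination.
\end{theorem}

The packing is returned as at most $2|A|$ cycles with multiplicities. We count rounding down as an elementary operation; it is applied at most $|A|$ times to numbers depending on $w$. On tournaments the algorithms of \cite{SYZ} are faster than ours.

Our third theorem concerns the characterization problem. It also covers a property studied for tournaments by Chen et al.\ \cite{CDZZ3}. Call $G$ {\em FAS Mengerian} if, whenever $w\in\mathbb Z_+^A$ and $k$ is a positive integer with $w(C)\ge k$ for all cycles $C$, there are $k$ FAS's that together use each arc $e$ at most $w(e)$ times.

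\begin{theorem}\label{thm:hard}
It is co-$NP$-complete to decide whether a digraph is CM (equivalently, CI), and co-$NP$-hard to decide whether it is FAS Mengerian. Both statements hold even for orientations of simple graphs having a vertex $r$ such that
\begin{itemize}
\item[(i)] exactly one cycle avoids $r$; and
\item[(ii)] every vertex other than $r$ has indegree one or outdegree one.
\end{itemize}
\end{theorem}

Condition (i) is best possible, because a digraph in which all cycles pass through one vertex is CM by the max-flow min-cut theorem. Unless $P=NP$, Theorem \ref{thm:hard} rules out a characterization of CM digraphs by efficiently detectable forbidden structures. Unless $NP=$ co-$NP$, it also rules out any structural description that can be verified in polynomial time. Tournaments admit both kinds of characterization \cite{CDZZ1,CDZZ2,CDZZ3}. The closest earlier hardness result is that of Ding, Feng, and Zang \cite{DFZ} on the integrality and total dual integrality of explicitly given $0$-$1$ systems.

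The paper is arranged as follows. Section 2 collects some facts about fractional packings. In Section 3 we prove Theorem \ref{thm:dual}. In Section 4 we turn this proof into an algorithm for small weights, and reduce arbitrary weights to small ones. In Section 5 we prove Theorem \ref{thm:hard}.

\section{Preliminaries}

Throughout, $n:=|V|$ and $m:=|A|$. Parallel arcs are allowed. Loops, isolated vertices and acyclic digraphs are trivial for our problems, so we exclude them; thus $m\ge2$. The incidence vector of $S\subseteq A$ is denoted by $\chi^S$, and $w(S):=w^T\chi^S$.

It is convenient to record a fractional packing together with its unused capacities. An {\em item} is a cycle or a set consisting of one arc. Put $\rho(S):=1$ if the item $S$ is a cycle and $\rho(S):=0$ otherwise. A {\em decomposition} of $w$ is a nonnegative real function $y$ on the items with $\sum_S y(S)\chi^S=w$. Its {\em value} is $\val(y):=\sum_S y(S)\rho(S)$, and its {\em gap} is $\gamma(y):=\tau_w-\val(y)$. The maximum value of a decomposition is $\nu_w^*$, so gaps are nonnegative.

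For an FAS $F$ and an item $S$, let $\ex_F(S):=|S\cap F|-\rho(S)$. This is an integer between $0$ and $n$. Every decomposition $y$ of $w$ satisfies
\begin{equation}\label{eq:slack}
w(F)-\val(y)=\sum_S y(S)\,\ex_F(S).\tag{$*$}
\end{equation}
We call $y$ {\em basic} if the vectors $\chi^S$ with $y(S)>0$ are linearly independent.

\begin{lemma}\label{lem:basic}
Let $y$ be a decomposition of $w$ whose support has $s$ items.
\begin{itemize}
\item[(i)] A basic decomposition of $w$ with value at least $\val(y)$ can be found using at most $s+1$ Gaussian eliminations.
\item[(ii)] If $y$ is basic, then $\val(y)=q^Tw/d$ for some integer $d$ with $1\le d\le m!$ and some $q\in\mathbb Z^A$ with $\|q\|_\infty\le m!$.
\end{itemize}
\end{lemma}

{\bf Proof.} (i) If $y$ is not basic, find $z\ne0$, vanishing outside the support of $y$, with $\sum_S z(S)\chi^S=0$. Choose its sign so that $\sum_S z(S)\rho(S)\ge0$. Since the vectors $\chi^S$ are nonnegative and nonzero, $z$ has a negative entry. Add to $y$ the largest multiple of $z$ that keeps it nonnegative. The support shrinks and the value does not decrease. Repeat until $y$ is basic.

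(ii) Extend the support of $y$ by one-arc items to obtain $m$ items whose incidence vectors are the columns of a nonsingular $0$-$1$ matrix $B$. On these items $y=B^{-1}w$, so $\val(y)=\rho^TB^{-1}w$. Take $d:=|\det B|$ and $q^T:=d\,\rho^TB^{-1}$. By Cramer's rule, each entry of $q$ is, up to sign, the determinant of a $0$-$1$ matrix of order $m$. \qed\\

The next lemma will bound the number of iterations of our algorithm independently of $w$. Bounds of this kind on rapidly decreasing sequences were used by Radzik \cite{Ra} to analyze Newton's method. Set $L:=m\,(m!)^2\,(2\cdot m!)^m$, so that $\ln L=O(m^2\log m)$.

\begin{lemma}\label{lem:gaps}
Let $y_0,y_1,\ldots,y_m$ be basic decompositions of $w$ with $\gamma(y_0)\ge\gamma(y_1)\ge\cdots\ge\gamma(y_m)>0$. Then $\gamma(y_i)\le L\,\gamma(y_{i+1})$ for some $i<m$.
\end{lemma}

{\bf Proof.} Let $F$ be a minimum FAS, and let $d_i,q_i$ be given by Lemma \ref{lem:basic}(ii) for $y_i$. The integral vector $z_i:=d_i\chi^F-q_i$ satisfies $\|z_i\|_\infty\le 2\cdot m!$ and $z_i^Tw=d_i\gamma(y_i)>0$. The $m+1$ vectors $z_i$ are linearly dependent. Applying Cramer's rule to a minimal dependent subfamily, we get integers $\alpha_i$, not all zero, with $\sum_i\alpha_iz_i=0$ and $|\alpha_i|\le m!\,(2\cdot m!)^m$. Thus $\sum_i\alpha_id_i\gamma(y_i)=0$. Let $i$ be the least index with $\alpha_i\ne0$. Then $i<m$, and
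\[
\gamma(y_i)\le|\alpha_i|\,d_i\gamma(y_i)\le\sum_{j>i}|\alpha_j|\,d_j\gamma(y_j)\le L\,\gamma(y_{i+1}),
\]
as required. \qed

\section{Cycle Packings}

In this section we construct a maximum cycle packing from a chain of critical weight functions. Let $w\in\mathbb Z_+^A$ and $k:=\tau_w$. Put $w_{k+1}:=w$. For $i=k,k-1,\ldots,1$ in turn, let $w_i$ be a componentwise minimal integral vector such that
\[
0\le w_i\le w_{i+1}\quad\mbox{and}\quad\tau_{w_i}\ge i.
\]
Finally put $w_0:=0$. We call $w_0\le w_1\le\cdots\le w_k$ a {\em critical chain} for $w$.

\begin{lemma}\label{lem:chain}
Suppose that every critical weight function on $G$ is a circulation, and let $w_0,\ldots,w_k$ be a critical chain for $w$. Then the support of $w_i-w_{i-1}$ contains a cycle $C_i$ for each $1\le i\le k$, and any such cycles $C_1,\ldots,C_k$ form a cycle packing in $(G,w)$.
\end{lemma}

{\bf Proof.} Let $1\le i\le k$. Then $w_i\ne0$. By minimality, lowering any positive entry of $w_i$ by one brings the minimum weight of an FAS below $i$, while it lowers the weight of each FAS by at most one. Hence $\tau_{w_i}=i$ and $w_i$ is critical.

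So $w_0,\ldots,w_k$ are distinct circulations, and each $w_i-w_{i-1}$ is a nonzero nonnegative integral circulation. Its support therefore contains a cycle $C_i$, and $\chi^{C_i}\le w_i-w_{i-1}$. Summing over $i$ gives $\sum_i\chi^{C_i}\le w_k\le w$. \qed\\

{\bf Proof of Theorem \ref{thm:dual}.} Lemma \ref{lem:chain} shows that (ii) implies (iii), and (iii) implies (i) because $\nu_w\le\tau_w^*\le\tau_w$. It remains to derive (ii) from (i). Let $w$ be critical.

\vskip 1mm
(1) Every arc $e$ with $w(e)>0$ belongs to a minimum FAS in $(G,w)$.
\vskip 1mm

Indeed, let $w':=w-\chi^{\{e\}}$ and let $F$ be a minimum FAS in $(G,w')$. Then $\tau_w\le w(F)\le w'(F)+1\le\tau_w$. So equality holds throughout, and $e\in F$. This proves (1).

Since $G$ is CI, $w$ has a decomposition $y$ of value $\tau_w$. If $w(e)=0$, then $y(\{e\})=0$. If $w(e)>0$, apply \eqref{eq:slack} to a minimum FAS $F$ containing $e$. The left side is zero and $\ex_F(\{e\})=1$, so again $y(\{e\})=0$. Thus $w$ is a linear combination of incidence vectors of cycles, and hence a circulation. \qed

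\section{General Algorithms}

The purpose of this section is to prove Theorem \ref{thm:alg}. We assume throughout that $G$ is CM. To compute a critical chain we must be able to decide whether $\tau_u\ge k$. Since $\nu_u^*=\tau_u$ is an integer, an approximate packing suffices. We obtain one by the multiplicative weights method, in the manner of Garg and K\"onemann \cite{GK}.

\begin{lemma}\label{lem:test}
Let $u\in\mathbb Z_+^A$, let $k$ be a positive integer, and let $T:=16k^3\lceil\log_2m\rceil$. There is a procedure ${\rm Test}(u,k)$ that decides whether $\tau_u\ge k$, using at most $T$ shortest cycle computations and time polynomial in $m$, $k$ and $u(A)$. If $\tau_u\ge k$, it also returns a decomposition of $u$ with value at least $k-1/2$, supported on at most $T+m$ items.
\end{lemma}

{\bf Proof.} Let $A^+$ be the support of $u$. If $(V,A^+)$ is acyclic, then $\tau_u=0$ and we answer no. Otherwise set $\varepsilon:=1/(4k)$ and $p(e):=1$ for all $e\in A^+$. We write $\Phi$ for the current value of $\sum_{e\in A^+}p(e)$. Perform the following step $T$ times.
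\begin{quote}
Give each $e\in A^+$ the length $\ell(e):=p(e)/u(e)$, and find a shortest cycle $C$ in $(V,A^+)$. If $\ell(C)>\Phi/k$, answer no and stop. Otherwise record $C$, and multiply $p(e)$ by $1+\varepsilon/u(e)$ for each $e\in C$.
\end{quote}

Suppose that some step answers no. Define $x:=\ell/\ell(C)$ on $A^+$ and $x:=1$ elsewhere. Then $Mx\ge{\bf 1}$ and $u^Tx=\Phi/\ell(C)<k$. So $\tau_u=\tau_u^*<k$, and the answer is correct.

Suppose instead that $T$ cycles are recorded, of which $h(e)$ contain the arc $e$. Each step increases $\Phi$ by $\varepsilon\ell(C)\le\varepsilon\Phi/k$. Hence at the end, by Bernoulli's inequality, every $e\in A^+$ satisfies
\[
(1+\varepsilon)^{h(e)/u(e)}\le(1+\varepsilon/u(e))^{h(e)}=p(e)\le\Phi\le m\exp(\varepsilon T/k).
\]
Take logarithms, and use $\ln(1+\varepsilon)\ge\varepsilon/(1+\varepsilon)$ and $\ln m\le\varepsilon^2T/k$. This gives $h(e)/u(e)\le(1+\varepsilon)^2T/k$. So we obtain a fractional packing by giving each of the $T$ recorded cycles the multiplicity $k/((1+\varepsilon)^2T)$. Its value is
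\[
k/(1+\varepsilon)^2\ge k(1-2\varepsilon)=k-1/2.
\]
As $\tau_u$ is an integer, $\tau_u\ge k$. We answer yes, and complete the packing to a decomposition with one-arc items. All numbers used have size polynomial in $m$, $k$ and $u(A)$. \qed

\begin{lemma}\label{lem:small}
Given $u\in\mathbb Z_+^A$ and $k=\tau_u$, a maximum cycle packing and a minimum FAS in $(G,u)$ can be found in time polynomial in $m$ and $u(A)$, using at most $u(A)+2km$ calls of {\rm Test}.
\end{lemma}

{\bf Proof.} We first compute a critical chain $u_0,\ldots,u_k$ for $u$. To obtain $u_i$ from $u_{i+1}$, scan the arcs once. Lower the weight of the current arc in unit steps for as long as it stays nonnegative and the minimum weight of an FAS stays at least $i$. A step that is refused would also be refused later in the scan, so the resulting vector is minimal. In total at most $u(A)$ steps are accepted and at most $km$ are refused. By Theorem \ref{thm:dual} and Lemma \ref{lem:chain}, the chain yields a cycle packing of size $k$.

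For the FAS we use self-reduction, as in \cite{SYZ}. Suppose $k>0$. For an arc $e$ with $0<u(e)\le k$, let $u^e$ arise from $u$ by changing $u(e)$ to zero. Then $\tau_{u^e}\ge k-u(e)$, with equality if $e$ lies in a minimum FAS. So some such arc gives equality, and the calls ${\rm Test}(u^e,k-u(e)+1)$ identify one. Replace $(u,k)$ by $(u^e,k-u(e))$ and repeat. After at most $k$ rounds the minimum weight of an FAS is zero. The arcs of current weight zero then form an FAS, whose original weight is the original value of $k$. \qed\\

To handle large weights we improve a decomposition step by step. By \eqref{eq:slack}, whether a decomposition is optimal depends only on its support, so an improvement can be found using small weights. As in the maximum capacity augmentation rule of Edmonds and Karp \cite{EK}, we rearrange the items of largest multiplicity first.

\vskip 2mm
{\bf Proof of Theorem \ref{thm:alg}.} We maintain a basic decomposition $y$ of $w$. Initially $y(\{e\})=w(e)$ for each arc $e$, and $y$ vanishes on cycles.

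\vskip 1mm
{\bf Step 1.} List the support of $y$ as $S_1,\ldots,S_p$, so that $y(S_1)\ge\cdots\ge y(S_p)$. For $0\le j\le p$, set
\[
u_j:=\sum_{i\le j}\chi^{S_i}\quad\mbox{and}\quad k_j:=\sum_{i\le j}\rho(S_i).
\]
Call ${\rm Test}(u_j,k_j+1)$ for $j=1,\ldots,p$. If every answer is no, go to Step 3.

\vskip 1mm
{\bf Step 2.} Let $j$ be the least index with answer yes, let $z$ be the decomposition of $u_j$ that was returned, and let $\theta:=y(S_j)$. Subtract $\theta$ from each of $y(S_1),\ldots,y(S_j)$, and then add $\theta z$ to $y$. Make $y$ basic by Lemma \ref{lem:basic}(i), and return to Step 1.

\vskip 1mm
{\bf Step 3.} Let $w':=w-\sum_{i}\lfloor y(S_i)\rfloor\chi^{S_i}$. By Lemma \ref{lem:small}, find a minimum FAS $F$ in $(G,u_p)$ and a maximum cycle packing $\mathcal Q$ in $(G,w')$. Return $F$, and return $\mathcal Q$ together with $\lfloor y(S_i)\rfloor$ copies of each $S_i$ that is a cycle.

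\vskip 1mm
Note that $p\le m$, and that $\tau_{u_j}\ge k_j$ for all $j$. Thus the answer for $j$ is no exactly when $\tau_{u_j}=k_j$. Step 2 keeps $y$ nonnegative, and it removes and restores the same vector $\theta u_j$. So $y$ remains a decomposition of $w$.

\vskip 1mm
(1) If Step 2 turns $y$ into $y'$, then $\gamma(y)>0$ and $\gamma(y')\le\left(1-\frac1{2mn}\right)\gamma(y)$.
\vskip 1mm

Since $\val(z)\ge k_j+1/2$, we have $\gamma(y')\le\gamma(y)-\theta/2$. In particular $\gamma(y)>0$. By the choice of $j$, we have $\tau_{u_{j-1}}=k_{j-1}$; this also holds for $j=1$, as $u_0=0$. Let $F'$ be a minimum FAS in $(G,u_{j-1})$. Then $\sum_{i<j}\ex_{F'}(S_i)=u_{j-1}(F')-k_{j-1}=0$, so $\ex_{F'}(S_i)=0$ for all $i<j$. Now \eqref{eq:slack} gives
\[
\gamma(y)\le w(F')-\val(y)=\sum_{i\ge j}y(S_i)\,\ex_{F'}(S_i)\le mn\theta,
\]
and (1) follows.

\vskip 1mm
(2) Step 2 is executed $O(m^4n\log m)$ times.
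\vskip 1mm

Let $R:=\lceil2mn\ln L\rceil+1$, and suppose that there are more than $mR$ executions. For $0\le i\le m$, let $y_i$ be the basic decomposition after $iR$ of them. By (1), every $\gamma(y_i)$ is positive, and $\gamma(y_{i+1})<\gamma(y_i)/L$ for all $i<m$. This contradicts Lemma \ref{lem:gaps}, so (2) holds.

\vskip 1mm
(3) Step 3 returns a minimum FAS and a maximum cycle packing in $(G,w)$.
\vskip 1mm

When Step 3 is reached, $\tau_{u_p}=k_p$. As in the proof of (1), it follows that $\ex_F(S_i)=0$ for all $i$. By \eqref{eq:slack}, $w(F)=\val(y)\le\tau_w$, so $F$ is a minimum FAS in $(G,w)$ and $\val(y)=\tau_w$.

The fractional parts of the numbers $y(S_i)$ form a decomposition $\bar y$ of the nonnegative integral vector $w'$. Applying \eqref{eq:slack} again, we get $w'(F)=\val(\bar y)\le\tau_{w'}$. Hence $\tau_{w'}=\val(\bar y)<m$, which is the value needed as input in Lemma \ref{lem:small}. So $\mathcal Q$ has size $\val(\bar y)$, and the returned packing has size $\val(y)=\tau_w$. It has at most $2m$ distinct cycles. This proves (3).

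Every call of Test and of Lemma \ref{lem:small} involves weights at most $m$ and a parameter at most $m+1$, so it takes time polynomial in $m$ alone. Each use of Lemma \ref{lem:basic}(i) starts from a support of size $O(m^3\log m)$. By (2), the total number of operations is polynomial in $m$.

It remains to bound the sizes of the numbers. At the end of Step 2 we recompute $y$ from its support as $B^{-1}w$, as in the proof of Lemma \ref{lem:basic}(ii), so sizes do not accumulate between iterations. Within Lemma \ref{lem:basic}(i), each dependence can be chosen integral with entries at most $m!$ in absolute value. Each update then multiplies the common denominator of $y$ by at most $m!$, while all values of $y$ stay below $w(A)+1$. Thus all numbers have polynomial size. \qed\\

The output certifies its own optimality. Hence the algorithm may be run, with a polynomial time limit, on an arbitrary digraph. Either it returns an FAS and a cycle packing of equal value, or its failure shows that the digraph is not CM. In particular, one need not solve the recognition problem in order to use it.

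\section{Recognition}

In this section we prove Theorem \ref{thm:hard} by a reduction from satisfiability. We first encode a formula as a path problem with forbidden pairs, following Gabow, Maheshwari, and Osterweil \cite{GMO}. We then build a digraph that fails to be CI exactly when an undirected path can avoid a directed one. The hardness of such mixed linkage problems was shown by Bang-Jensen and Kriesell \cite{BK}.

Let $\varphi$ be a formula in conjunctive normal form with $h\ge1$ nonempty clauses. By adding clauses of the form $v\vee\bar v$, we may assume that every variable occurs both positively and negatively. An {\em occurrence} is a clause together with one of its literals, and two occurrences {\em conflict} if their literals are complementary. Let $X$ have one vertex $x_{\alpha\beta}$ for each ordered pair $(\alpha,\beta)$ of conflicting occurrences. Then $X$ is partitioned into the pairs $\{x_{\alpha\beta},x_{\beta\alpha}\}$, which we denote by $X_1,\ldots,X_\ell$.

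Construct an undirected graph $H$ as follows. Take new vertices $y_0,\ldots,y_h$. For each occurrence $\alpha$ in the $j$th clause, join $y_{j-1}$ to $y_j$ by a path $R_\alpha$. The internal vertices of $R_\alpha$ are all the vertices $x_{\alpha\beta}$, in any order, with a new vertex inserted between every two consecutive ones. Then $H$ is bipartite, with sides $X$ and $Y:=V(H)\de X$.

Call a $y_0$-$y_h$ path in $H$ {\em admissible} if it contains at most one vertex of each $X_i$. The $y_0$-$y_h$ paths are obtained by choosing one $R_\alpha$ for each clause, and such a path is admissible exactly when no two chosen occurrences conflict. Hence {\em $H$ has an admissible path if and only if $\varphi$ is satisfiable.}

Let $N$ be the digraph whose vertices are those of $H$ together with $s,t,p_1,q_1,p_2,q_2$ and $c_i,d_i$ for $1\le i\le\ell$, and whose arcs are
\begin{itemize}
\item the edges of $H$, directed from $X$ to $Y$, and the arcs $yt$ for all $y\in Y$;
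\item the arcs $c_ix$ and $xd_i$ for all $1\le i\le\ell$ and $x\in X_i$;
\item the arcs $sc_1$, $d_1c_2,\ldots,d_{\ell-1}c_\ell$, $d_\ell p_1$;
\item the arcs of the cycle $K:=\{p_1q_1,\,q_1p_2,\,p_2q_2,\,q_2p_1\}$; and
\item the arcs $sp_2$, $q_1y_0$ and $q_2y_h$.
\end{itemize}
Every arc outside $K$ goes forward in the order $s,c_1,X_1,d_1,\ldots,c_\ell,X_\ell,d_\ell,V(K),Y,t$. So $K$ is the only cycle of $N$.

Let $G$ arise from $N$ by identifying $s$ and $t$ into one vertex $r$; arcs keep their names. The cycles of $G$ are $K$ and the $s$-$t$ paths of $N$. The digraph $G$ is an orientation of a simple graph. The vertices $c_i$, $q_1$, $q_2$ and those in $X$ have indegree one, while the vertices $d_i$, $p_1$, $p_2$ and those in $Y$ have outdegree one. Thus $G$ satisfies conditions (i) and (ii) of Theorem \ref{thm:hard}.

\begin{lemma}\label{lem:yes}
If $H$ has an admissible path, then $G$ is not CI.
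\end{lemma}

{\bf Proof.} Let $v_0x_1v_1\cdots x_kv_k$ be an admissible path, where $v_0=y_0$, $v_k=y_h$, and $x_1,\ldots,x_k\in X$. Since it misses a vertex of each $X_i$, there is an $s$-$p_1$ path $P$ in $N$ that passes through $c_1,d_1,\ldots,c_\ell,d_\ell$ and avoids $x_1,\ldots,x_k$. For $x_j\in X_i$, let $P_j$ consist of the subpath of $P$ from $s$ to $c_i$ followed by the arc $e_j:=c_ix_j$. Consider the following $2k+3$ cycles of $G$:
\begin{itemize}
\item $K$;
\item $P\cup\{p_1q_1,\,q_1v_0,\,v_0t\}$ and $\{sp_2,\,p_2q_2,\,q_2v_k,\,v_kt\}$; and
\item $P_j\cup\{x_jv_{j-1},\,v_{j-1}t\}$ and $P_j\cup\{x_jv_j,\,v_jt\}$ for $1\le j\le k$.
\end{itemize}
Let $A'$ be their union, and let
\[
Z:=\{p_1q_1,\,p_2q_2\}\cup\{e_1,\ldots,e_k\}\cup\{v_0t,\ldots,v_kt\}.
\]
Then $|Z|=2k+3$. As $P\cap Z=\emptyset$, each arc of $Z$ lies in exactly two of the listed cycles.

Every cycle contained in $A'$ has at least two arcs in $Z$. This is clear for $K$. Any other such cycle is an $s$-$t$ path, whose last arc is some $v_jt\in Z$. The vertex before $v_j$ on this path is one of $q_1,q_2,x_1,\ldots,x_k$, and the only arc entering that vertex also belongs to $Z$.

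Let $w$ be $1$ on $Z$, $2k+3$ on $A'\de Z$, and $0$ outside $A'$. Giving each listed cycle multiplicity $1/2$ shows that $\nu_w^*\ge k+3/2$. The vector $x$ that is $1/2$ on $Z$, $0$ on $A'\de Z$, and $1$ outside $A'$ satisfies $Mx\ge{\bf 1}$ and $w^Tx=k+3/2$. Hence $\tau_w^*=k+3/2$, which is not an integer. \qed

\begin{lemma}\label{lem:no}
If $H$ has no admissible path, then $G$ is FAS Mengerian.
\end{lemma}

{\bf Proof.} Let $w\in\mathbb Z_+^A$, and let $k$ be a positive integer with $w(C)\ge k$ for all cycles $C$. A {\em shore} is a set $U\subseteq V(N)$ with $s\in U$ and $t\notin U$. Let $\delta(U)$ be the set of arcs leaving $U$, and put $\kappa(U):=|\delta(U)\cap K|$. Then $\kappa(U)\in\{0,1,2\}$, and $\delta(U)$ meets every cycle of $G$ except possibly $K$.

There are shores $U_1,\ldots,U_k$ such that

\vskip 1mm
(1) $\sum_{i=1}^k\chi^{\delta(U_i)}\le w$.
\vskip 1mm

\noindent For example, let $U_i$ consist of the vertices whose $w$-distance from $s$ in $N$ is less than $i$. Among all lists of $k$ shores satisfying (1), choose one with the fewest members $U$ having $\kappa(U)=2$.

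\vskip 1mm
(2) The list does not contain both a shore $U$ with $\kappa(U)=2$ and a shore $W$ with $\kappa(W)=0$.
\vskip 1mm

Suppose it does. Replace $U$ by the set of vertices reachable from $s$ in the induced subgraph $N[U]$. This replaces $\delta(U)$ by a subset, so (1) is preserved, and $\kappa(U)$ is still $2$ by the choice of the list.

Since $\kappa(U)=2$, the set $U\cap V(K)$ is $\{p_1,p_2\}$ or $\{q_1,q_2\}$. It is the former, because $q_1$ can be entered only from $p_1$. An $s$-$p_1$ path in $N[U]$ avoids $q_2$, and so it ends with the arc $d_\ell p_1$. Tracing this path backwards, we see that $U$ contains all the vertices $c_i,d_i$ and at least one vertex of each $X_i$.

We shall find shores $U'$ and $W'$ such that
\[
\kappa(U')=\kappa(W')=1\quad\mbox{and}\quad\chi^{\delta(U')}+\chi^{\delta(W')}\le\chi^{\delta(U)}+\chi^{\delta(W)}.
\]
Substituting them for $U$ and $W$ then contradicts the choice of the list. As $\kappa(W)=0$, there are two cases.

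\vskip 1mm
{\bf Case 1.} $W\cap V(K)=\emptyset$. Set $U':=U\de\{p_2\}$ and $W':=W\cup\{p_2\}$. The arcs incident with $p_2$ are $sp_2$, $q_1p_2$ and $p_2q_2$, and $q_1,q_2\notin U\cup W$. Hence $\delta(U')$ arises from $\delta(U)$ by replacing $p_2q_2$ with $sp_2$, and $\delta(W')$ arises from $\delta(W)$ by the opposite replacement. So $U'$ and $W'$ are as required.

\vskip 1mm
{\bf Case 2.} $V(K)\subseteq W$. Let $J$ be the vertex set of the component containing $q_1$ in the underlying undirected graph of $N[W\de U]$. The set $W\de U$ is contained in $V(H)\cup\{q_1,q_2\}$, and it misses a vertex of each $X_i$. Within this set, $q_1$ can be adjacent only to $y_0$, and $q_2$ only to $y_h$. Since $H$ has no admissible path, it follows that $q_2\notin J$.

Set $U':=U\cup J$ and $W':=W\de J$. These are shores, and each contains exactly three vertices of $K$, so $\kappa(U')=\kappa(W')=1$. An arc with both ends or neither end in $J$ contributes equally to the two sides of the required inequality. Consider an arc between $a\in J$ and $b\notin J$. By the definition of $J$, we have $b\notin W\de U$.
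\begin{itemize}
\item An arc $ab$ is not in $\delta(W')$. If it is in $\delta(U')$, then $b\notin U$, so $b\notin W$ and $ab\in\delta(W)$.
\item An arc $ba$ is not in $\delta(U')$. If it is in $\delta(W')$, then $b\in W$, so $b\in U$ and $ba\in\delta(U)$.
\end{itemize}
Thus the inequality holds, and (2) is proved.

\vskip 1mm
Let $j$ be the number of shores $U_i$ with $\kappa(U_i)=0$. If $j=0$, then $\delta(U_1),\ldots,\delta(U_k)$ are the desired FAS's. Otherwise, by (2), these sets use exactly $k-j$ units of weight on $K$. Since $w(K)\ge k$, we can add one arc of $K$ to each of the $j$ sets that miss $K$ without exceeding $w$. This again gives $k$ FAS's as desired. \qed\\

{\bf Proof of Theorem \ref{thm:hard}.} We need two standard facts, which hold for every digraph.

\vskip 1mm
(1) Every FAS Mengerian digraph is CI.
\vskip 1mm

Given $w$, let $x$ be a rational vector attaining $\tau_w^*$, and let $k$ be a positive integer such that $kx$ is integral. Every cycle has weight at least $k$ under $kx$. So there are FAS's $F_1,\ldots,F_k$ with $\sum_i\chi^{F_i}\le kx$, and one of them satisfies $w(F_i)\le w^Tx$. This proves (1).

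\vskip 1mm
(2) The problem of deciding whether a digraph is CI belongs to co-$NP$.
\vskip 1mm

Let $Q:=\{x\ge0:\ Mx\ge{\bf 1}\}$. If all vertices of $Q$ are integral, then the digraph is CI. If $x$ is a nonintegral vertex, take $m$ linearly independent constraints that are tight at $x$, and let $w$ be the sum of their coefficient vectors. Then $x$ is the unique minimizer of $w^Tx$ over $Q$, so $\tau_w^*<\tau_w$. The vector $x$ and these $m$ constraints form a certificate of polynomial size, and the condition $Mx\ge{\bf 1}$ is checked by a shortest cycle computation. This proves (2).

The digraph $G$ is constructed from $\varphi$ in polynomial time. If $\varphi$ is satisfiable, then $G$ is not CI by Lemma \ref{lem:yes}. Hence it is not CM, and by (1) it is not FAS Mengerian. If $\varphi$ is unsatisfiable, then $G$ is FAS Mengerian by Lemma \ref{lem:no}, CI by (1), and CM by Theorem \ref{thm:dual}. So all three properties are co-$NP$-hard to recognize. By (2) and Theorem \ref{thm:dual}, recognizing CI digraphs and recognizing CM digraphs are the same co-$NP$-complete problem. \qed\\

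Theorem \ref{thm:hard} leaves room for a characterization by forbidden structures that are hard to detect, and the proof of Lemma \ref{lem:yes} suggests a candidate. It consists of an odd set $Z$ of arcs and $|Z|$ cycles, such that each arc of $Z$ lies in exactly two of the cycles and every cycle in their union has at least two arcs in $Z$. By the same proof, no CM digraph contains such a configuration. We have not been able to decide whether every digraph that is not CM contains one.

\end{document}
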